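# Infinitely many exotic diffeomorphisms of the Enriques surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the group of smooth mapping classes of the Enriques surface that are topologically trivial surjects onto $\bigoplus_{\mathbb N}\mathbb Z/2$. Thus an irreducible closed 4-manifold with finite fundamental group can have an infinitely generated group of exotic diffeomorphisms. In particular, the smooth Torelli group of the Enriques surface, which was conjectured to be trivial, is infinite. The proof uses a relative, Real version of Szymik's cohomotopy class for families.

## 1. Introduction

For a closed smooth manifold $X$, put
$$\operatorname{Ex}(X)=\ker\big(\pi_0\operatorname{Diff}(X)\to\pi_0\operatorname{Homeo}(X)\big).$$
In dimensions at least 6 this group is finite, by smoothing theory. A 4-manifold is *irreducible* if every smooth connected sum decomposition of it has a homotopy sphere as a summand.

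### Previous results

Ruberman [Ru] found 4-manifolds for which $\operatorname{Ex}(X)$ is infinitely generated. Baraglia [B3] and Konno [Ko] found simply connected 4-manifolds with infinitely generated mapping class groups; see also [BT, B4]. All these examples are reducible.

Baraglia and Konno [BK] found the first exotic diffeomorphisms of irreducible 4-manifolds. Further simply connected examples are in [KLMM1, YZ], and aspherical ones are in [KLMM2]. Recently Kang, Park and Taniguchi [KPT] proved that $\operatorname{Ex}(S^4)$ and $\operatorname{Ex}(K3)$ are nontrivial. To my knowledge, $\operatorname{Ex}(X)$ was not known to be infinite for any irreducible closed $X$ with finite fundamental group.

The smooth Torelli groups of the K3 and Enriques surfaces, that is, the groups of mapping classes acting trivially on homology, were conjectured to be trivial (see [Ra] and [Ch, §1]). The K3 case is disproved in [KPT]. We treat the Enriques surface.

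### The result

Let $E=K/\iota$ be an Enriques surface, where $K$ is a K3 surface and $\iota$ is a free holomorphic involution. All Enriques surfaces are diffeomorphic.

The manifold $E$ is irreducible. Indeed, one summand $Y$ in any decomposition is simply connected, and it splits off $K$ twice. Since $K$ is spin and has a nonzero Seiberg–Witten invariant, $Y$ is spin with $b^+(Y)=0$. Donaldson's theorem then gives $b_2(Y)=0$.

Let $\mathcal T$ be the group of diffeomorphisms of $K$ that commute with $\iota$ and act trivially on $H^2(K;\mathbb Z)$. It embeds in $\operatorname{Diff}(E)$ as a union of components. Put $I(E)=\pi_0\mathcal T$. Then $\operatorname{Ex}(E)\subset I(E)$. Since $H_2(K)\to H_2(E)$ is onto, $I(E)$ lies in the smooth Torelli group of $E$. Finally, let
$$\Delta=\{\alpha\in H^2(K;\mathbb Z):\ \iota^*\alpha=-\alpha,\ \alpha^2=-2\}.$$
This set is infinite, by (2.1) below.

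**Theorem.** *There are elements $f_\alpha\in I(E)$, indexed by $\alpha\in\Delta/\pm$, and a homomorphism*
$$w:I(E)\longrightarrow\bigoplus_{\alpha\in\Delta/\pm}(\mathbb Z/2)\,e_\alpha$$
*with the following properties.*

* *(a) $w(f_\alpha)=e_\alpha$ for every $\alpha$.*
* *(b) The homologically trivial lift of $f_\alpha$ is smoothly isotopic to the identity of $K$.*
* *(c) $w(\operatorname{Ex}(E))$ is infinite.*

*Hence $\operatorname{Ex}(E)$, $I(E)$ and every group between them surject onto $\bigoplus_{\mathbb N}\mathbb Z/2$, and none of them is finitely generated.*

The theorem does not assert that the full mapping class group of $E$ is infinitely generated. It also leaves open the case of simply connected irreducible manifolds.

Parts (a) and (b) show that isotopic equivariant diffeomorphisms of $K$ need not descend to isotopic diffeomorphisms of $E$. This contradicts the Birman–Hilden property for $K\to E$ asserted in [Ra, Theorem A], as quoted in [Bi]. That property was used in [Ra] to link the two Torelli conjectures. We use nothing from [Ra].

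### Method

Szymik [Sz] regards the monopole maps of a family as one cohomotopy class on the Thom spectrum of the index bundle. He uses its existence to constrain families of K3 surfaces, and proposes it as an isotopy invariant via mapping tori. We apply this idea, relative to the boundary, to families whose boundary consists of mapping tori.

We use the Real form of the equations [TW, Na]. The Euler class argument in §3 is a relative version of arguments of Baraglia [B1] and Konno–Nakamura [KN]. The use of roots and Ricci-flat metrics is modelled on Baraglia's proof [B2] that $\pi_1\operatorname{Diff}(K3)$ is infinitely generated. There each root defines a wall of codimension three. In the Real theory the walls have codimension two, so they detect mapping classes.

## 2. Loops of Ricci-flat metrics

### The lattice and its walls

Let $U$ be the hyperbolic plane, and let $M=U\oplus E_8$ with $E_8$ negative definite. By [BHPV, VIII.19], the lattice $H^2(K;\mathbb Z)$ with its involution is isomorphic to
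$$\Lambda=U\oplus M\oplus M,\qquad \theta(z,x,y)=(-z,y,x).$$
The eigenlattices $\Lambda^+$ and $\Lambda^-$ have signatures $(1,9)$ and $(2,10)$. If $u_0,v_0$ is a standard basis of the first summand $U$, then
$$\alpha_x=\big(u_0-(1+x^2)v_0,\ x,\ -x\big),\qquad x\in M, \tag{2.1}$$
are distinct elements of $\Delta/\pm$.

Let $\mathrm{Gr}$ be the contractible manifold of positive definite 2-planes in $\Lambda^-_{\mathbb R}$. Write $p_\Pi$ for orthogonal projection onto $\Pi\in\mathrm{Gr}$, and fix $\Pi_0\in \mathrm{Gr}$. The map $p_{\Pi_0}:\Pi\to\Pi_0$ is an isomorphism for every $\Pi$. Define
$$s_\alpha:\mathrm{Gr}\to\Pi_0,\qquad s_\alpha(\Pi)=p_{\Pi_0}p_\Pi(\alpha).$$
Its zero set is the *wall* $H_\alpha=\{\Pi:\Pi\perp\alpha\}$, which is nonempty.

At $\Pi\in H_\alpha$, the derivative of $p_\Pi(\alpha)$ in the direction $T\in\operatorname{Hom}(\Pi,\Pi^\perp)$ is the vector dual to $x\mapsto\alpha\cdot Tx$. It follows that $s_\alpha$ vanishes transversely and that distinct walls meet transversely. The walls are locally finite, because the roots orthogonal to planes in a compact set form a bounded set. Their complement $\mathrm{Gr}^\circ$ is therefore open and connected.

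For a loop $\gamma$ in $\mathrm{Gr}^\circ$, define
$$\nu(\gamma)=\sum_{\alpha\in\Delta/\pm}\operatorname{wind}(s_\alpha\circ\gamma)\,e_\alpha \pmod 2 .$$
The sum is finite, since $\gamma$ bounds a disc in $\mathrm{Gr}$. Let $\gamma_\alpha$ be a meridian of $H_\alpha$, that is, the boundary of a small disc that meets $H_\alpha$ once transversely and meets no other wall. Then $\nu(\gamma_\alpha)=e_\alpha$.

### Families

An *Enriques family* is a smooth bundle $\mathcal K\to B$ with fibre $K$ and structure group $\mathcal T$. It has a fibrewise involution $\iota$, and the cohomology of each fibre is identified with $\Lambda$. A fibrewise $\iota$-invariant metric $g$ gives a period map
$$\Pi_g:B\to\mathrm{Gr},\qquad \Pi_g(b)=H^+_{g_b}\cap\Lambda^-_{\mathbb R}.$$

We use the following classical facts [BHPV, VIII.11–14 and VIII.21].

Marked K3 surfaces have a fine, non-Hausdorff moduli space. Let $\mathcal P$ be the manifold of pairs $(\kappa,[\omega])\in\Lambda_{\mathbb R}\times\mathbb P(\Lambda_{\mathbb C})$ with
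$$\omega^2=0,\qquad \omega\cdot\bar\omega>0,\qquad \kappa\cdot\omega=0,\qquad \kappa^2>0.$$
Let $\mathcal P^\circ\subset\mathcal P$ consist of the pairs for which no $(-2)$-vector of $\Lambda$ is orthogonal to both $\kappa$ and $\omega$. The period map identifies the space of marked K3 surfaces with a Kähler class with $\mathcal P^\circ$, real-analytically. So $\mathcal P^\circ$ carries a smooth family of marked K3 surfaces, and $O(\Lambda)$ acts on this family by changing the marking. If $\kappa\in\Lambda^+_{\mathbb R}$ and $\omega\in\Lambda^-_{\mathbb C}$, then $\theta$ fixes $(\kappa,[\omega])$ and acts on the fibre as a free holomorphic involution.

Orient the planes $\Pi\in\mathrm{Gr}$ continuously. Let $\omega_\Pi=x+iy$ for an oriented orthonormal basis $x,y$ of $\Pi$. Choose $\kappa\in\Lambda^+_{\mathbb R}$ with $\kappa^2>0$ that is *generic*, meaning that $\kappa^\perp\cap\Lambda=\Lambda^-$. Then $\Pi\mapsto(\kappa,[\omega_\Pi])$ maps $\mathrm{Gr}^\circ$ into $\mathcal P^\circ$. Pulling back gives an Enriques family
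$$\mathcal K_\kappa\to\mathrm{Gr}^\circ .$$

Give each fibre Yau's Ricci-flat Kähler metric in the class $\kappa$. This metric is $\iota$-invariant by uniqueness, and it varies smoothly by the implicit function theorem. Its space $H^+$ is spanned by $\kappa$ and $\Pi$. So the period map of $\mathcal K_\kappa$ is the inclusion $\mathrm{Gr}^\circ\subset\mathrm{Gr}$.

Take $K$ to be the fibre over a base point. Any base point and any generic $\kappa$ will do until §5, where we make a specific choice. Join each $\gamma_\alpha$ to the base point by a path, and **define $f_\alpha\in I(E)$ to be the monodromy of $\mathcal K_\kappa$ along $\gamma_\alpha$.**

**Proof of Theorem (b).** The loop $\gamma_\alpha$ bounds a disc in $\mathrm{Gr}$, and hence in $\mathcal P$. The set $\mathcal P\setminus\mathcal P^\circ$ is a locally finite union of submanifolds of codimension three. So the disc can be perturbed into $\mathcal P^\circ$ relative to its boundary. The underlying K3 bundle over $\gamma_\alpha$ therefore extends over a disc, and its monodromy is isotopic to the identity. ∎

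## 3. A parity theorem

**Proposition 3.1.** *Let $B$ be a compact connected surface with nonempty boundary, possibly nonorientable. Let $\mathcal K\to B$ be an Enriques family with a fibrewise $\iota$-invariant metric $g$. Suppose that $g_b$ is Ricci-flat and $\Pi_g(b)\in\mathrm{Gr}^\circ$ for all $b\in\partial B$. Then*
$$\sum_{C}\nu(\Pi_g|_C)=0,$$
*where $C$ runs over the boundary circles of $B$.*

*Proof.* Fix $\alpha\in\Delta$. We show that the coefficient of $e_\alpha$ vanishes.

**Step 1: a Real spin$^c$ structure.** The base is homotopy equivalent to a graph, the fibre is simply connected, and the monodromy on $\Lambda$ is trivial. So restriction to a fibre is an isomorphism on $H^2$, with $\mathbb Z$ or $\mathbb F_2$ coefficients. Hence the vertical tangent bundle is spin, and its spin$^c$ structures are determined by their first Chern classes.

Let $\mathfrak s$ be the structure with $c_1=2\alpha$, and let $W^\pm$ be its spinor bundles. Its Dirac operators have complex index
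$$\frac{c_1^2-\operatorname{sign}(K)}{8}=\frac{-8+16}{8}=1. \tag{3.1}$$

Since $\iota^*\alpha=-\alpha$, we have $\iota^*\mathfrak s\cong\bar{\mathfrak s}$. So $\iota$ lifts to an antilinear isometry $R$ of $W^\pm$ that is compatible with Clifford multiplication. Its square is multiplication by a function $\zeta:\mathcal K\to U(1)$. Since $R$ commutes with $R^2$, we have $\zeta\circ\iota=\bar\zeta$.

On each fibre write $\zeta=e^{i\psi}$. Then $\psi+\psi\circ\iota$ is a constant in $2\pi\mathbb Z$. The function $h=\frac12(\psi-\psi\circ\iota)$ does not depend on the choice of $\psi$, so it is defined and smooth on $\mathcal K$, and $\zeta=\pm e^{ih}$. Replacing $R$ by $e^{-ih/2}R$, we obtain $R^2=\pm1$.

By averaging, choose an $R$-invariant family $A$ of spin$^c$ connections. The curvature $F_A$ of the determinant connection satisfies $\iota^*F_A=-F_A$. Add to $A$ the unique coexact imaginary 1-form that makes $F_A$ harmonic on each fibre. This form is anti-invariant by uniqueness, so $A$ remains $R$-invariant.

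Now $R$ commutes with the Dirac operator $D_A$. If $R^2=-1$, then the kernel and cokernel of $D_A$ are quaternionic, which contradicts (3.1). Hence $R^2=1$, and $D_A$ has real index $1$ on $R$-fixed spinors.

**Step 2: the monopole map.** A subscript $-$ denotes forms with $\iota^*a=-a$. Consider the real Hilbert bundles over $B$
$$\mathcal U_0=i\Omega^1_-,\quad \mathcal U_1=\Gamma(W^+)^R,\quad \mathcal V_0=i\Omega^0_-\oplus i\Omega^+_-,\quad \mathcal V_1=\Gamma(W^-)^R,$$
with the $\mathcal U_j$ completed in $L^2_5$ and the $\mathcal V_j$ in $L^2_4$. The usual quadratic term of the Seiberg–Witten equations satisfies $q(R\phi)=-\iota^*q(\phi)$. So the monopole map restricts to
$$\Phi:\mathcal U_0\oplus\mathcal U_1\to\mathcal V_0\oplus\mathcal V_1,\qquad
\Phi(a,\phi)=\big(d^*a,\ 2d^+a+F_A^+-q(\phi),\ D_A\phi+a\cdot\phi\big).$$
It is equivariant for the group $\mathbb Z/2$ acting by $-1$ on $\mathcal U_1$ and $\mathcal V_1$, and trivially on $\mathcal U_0$ and $\mathcal V_0$.

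Write $\Phi=L+Q$, where $L=L_0\oplus L_1$ with $L_0=(d^*,2d^+)$ and $L_1=D_A$. The map $Q$ takes bounded sets to precompact sets. The zeros of $\Phi$ are Seiberg–Witten solutions in Coulomb gauge, so they form a bounded set [BF, §3].

Since $b_1(K)=0$, the operator $L_0$ is injective. Nonzero constants are not anti-invariant, so
$$\mathcal V_0=\operatorname{im}L_0\oplus H,$$
where $H$ is the rank two bundle of harmonic forms with fibres $i\Pi_g(b)$. We choose the inner product so that this sum is orthogonal. On the fixed set $\phi=0$, the map $Q$ is the section
$$\sigma=F_A^+=-4\pi i\,p_{\Pi_g}(\alpha)$$
of $H$. By hypothesis, $\sigma$ does not vanish on $\partial B$.

The map $\Phi$ has no zeros over $\partial B$. Indeed, the scalar curvature vanishes there, so the Weitzenböck formula forces $\phi=0$ at any zero. The remaining equation $L_0a+\sigma=0$ then forces $\sigma=0$.

**Step 3: finite-dimensional approximation.** Let $\mathcal D$ be the fibre product of closed disc bundles in $\mathcal U_0$ and $\mathcal U_1$, large enough to contain all zeros in its fibrewise interior. Let $\mathcal Z$ be the union of its fibrewise boundary and $\mathcal D|_{\partial B}$. A compact perturbation of a linear Fredholm map is proper on closed bounded sets. Hence $\|\Phi\|\ge2\varepsilon$ on $\mathcal Z$ for some $\varepsilon>0$.

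Trivialise $\operatorname{im}L_0$ and $\mathcal V_1$ by Kuiper's theorem. By compactness there are finite rank subbundles $V_0'\subset\operatorname{im}L_0$ and $V_1\subset\mathcal V_1$ such that:

* $V_1+\operatorname{im}L_1=\mathcal V_1$ in every fibre;
* the orthogonal projection $p$ onto $V=V_0'\oplus H\oplus V_1$ satisfies $\|(1-p)Q\|<\varepsilon$ on $\mathcal D$.

Put $U_0=L_0^{-1}(V_0')$ and $U_1=L_1^{-1}(V_1)$. If $V_1$ has rank $m$, then $U_1$ has rank $m+1$. Let $D$ and $Z$ be the intersections of $\mathcal D$ and $\mathcal Z$ with $U_0\oplus U_1$. Then $L+pQ$ is an equivariant map of pairs
$$F:(D,Z)\to(V,V\setminus0).$$
The quotient $D/Z$ is the Thom space of $U_0\oplus U_1$ relative to $\partial B$. Thus $F$ represents the relative, Real analogue of Szymik's class.

**Step 4: the Euler class.** We use $\mathbb Z/2$-equivariant Borel cohomology with $\mathbb F_2$ coefficients. Write $H^*(B\mathbb Z/2)=\mathbb F_2[x]$, and denote Thom classes by $\tau$. By the Thom isomorphism,
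$$F^*\tau_V=\beta\,\tau_{U_0}\tau_{U_1}\qquad\text{for some }\beta\in H^*(B,\partial B)[x].$$

Restrict this identity to the fixed set. There $F(a)=(L_0a,\sigma,0)$, and $L_0:U_0\to V_0'$ is an isomorphism. The classes $\tau_{U_1}$ and $\tau_{V_1}$ restrict to equivariant Euler classes. Put $e=\sigma^*\tau_H\in H^2(B,\partial B)$. Cancelling $\tau_{U_0}$ gives
$$e\cdot\big(x^m+w_1(V_1)x^{m-1}+\cdots\big)=\beta\cdot\big(x^{m+1}+w_1(U_1)x^m+\cdots\big).$$
The left side has degree at most $m$ in $x$. If $\beta\neq0$, the right side has degree at least $m+1$. So $\beta=0$, and the coefficient of $x^m$ gives $e=0$.

The projection $p_{\Pi_0}$ trivialises $H$ and identifies $\sigma$ with a constant multiple of $s_\alpha\circ\Pi_g$. So $\langle e,[B,\partial B]\rangle$ is the sum, modulo 2, of the winding numbers of $s_\alpha\circ\Pi_g$ along the boundary circles. This sum is therefore even. ∎

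## 4. The homomorphism $w$

A *Ricci-flat loop* $\ell$ is an Enriques family over $S^1$ with a fibrewise $\iota$-invariant Ricci-flat metric whose periods lie in $\mathrm{Gr}^\circ$. Write $\nu(\ell)$ for the value of $\nu$ on its period loop. Its monodromy defines a class
$$[\ell]\in H_1(I(E);\mathbb F_2)=I(E)/\langle\text{squares}\rangle .$$

**Lemma 4.1.** *If $[\ell_1]+\dots+[\ell_n]=0$, then $\nu(\ell_1)+\dots+\nu(\ell_n)=0$.*

*Proof.* Assume $n\geq 1$. The monodromies $\varphi_i$ satisfy $\varphi_1\cdots\varphi_n=\psi_1^2\cdots\psi_k^2$ for some $\psi_j\in I(E)$ and some $k\ge1$. Let $B$ be the sphere with $k$ crosscaps and $n$ holes. The relation defines a homomorphism $\pi_1B\to\pi_0\mathcal T$.

Since $B$ is homotopy equivalent to a graph, this homomorphism is the monodromy of an Enriques family over $B$. Its restrictions to the boundary circles are isomorphic to the $\ell_i$. Extend their metrics over $B$ by a partition of unity, average over $\iota$, and apply Proposition 3.1. ∎

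**Proof of Theorem (a).** By Lemma 4.1, the rule $[\ell]\mapsto\nu(\ell)$ defines a linear map on the subspace of $H_1(I(E);\mathbb F_2)$ spanned by Ricci-flat loops. Extend it linearly to the whole space. Let $w$ be its composite with $I(E)\to H_1(I(E);\mathbb F_2)$. Then $w(f_\alpha)=\nu(\gamma_\alpha)=e_\alpha$. ∎

We need one more property of $w$. Let $\rho$ be a diffeomorphism of $E$ with a lift $\tilde\rho$ that acts on $\Lambda$ as an involution $r$. Compose the local trivialisations of $\mathcal K_\kappa|_{\gamma_\alpha}$ with $\tilde\rho$. The result is a Ricci-flat loop with monodromy $\rho f_\alpha\rho^{-1}$. Its period loop is $r\gamma_\alpha$, which is a meridian of $H_{r\alpha}$. Hence
$$w(\rho f_\alpha\rho^{-1})=e_{r\alpha}. \tag{4.1}$$

## 5. Topological isotopy

We find a Dehn twist $\rho$ that commutes, up to topological isotopy, with a subgroup of index at most two in $I(E)$. The exotic diffeomorphisms will be commutators with $\rho$.

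### A sphere in $E$

Let $u,v$ be a standard basis of $U\subset M$, and let $\eta\in E_8$ be a root. The vectors
$$\delta_1=u-v,\qquad \delta_2=v+\eta$$
have square $-2$ and product $1$. They span a primitive sublattice $A_2\subset M$. Regard $M$ as the middle summand of $\Lambda$, and put $N=A_2\oplus\theta A_2$.

We now choose $\kappa$ and the base point. Take a positive vector $\kappa_*\in\Lambda^+_{\mathbb R}$ and a plane $\Pi_*\in\mathrm{Gr}$, both orthogonal to $N$ and otherwise very general. Then the lattice vectors orthogonal to both are exactly those of $N$. Squares in $N\cap\Lambda^-$ are divisible by 4, so $\Pi_*\in\mathrm{Gr}^\circ$. Take $\Pi_*$ as base point, and choose a generic $\kappa$ close to $\kappa_*$ with $\kappa\cdot\delta_1>0$ and $\kappa\cdot\delta_2>0$.

The Kähler cone of $K$ is the chamber containing $\kappa$ in the arrangement defined by the $(-2)$-classes of type $(1,1)$. Its walls correspond to the smooth rational curves. Near $\kappa_*$ only the roots of $N$ contribute, so $\delta_1,\delta_2,\theta\delta_1,\theta\delta_2$ define walls of this chamber.

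Thus $\delta_1$ and $\delta_2$ are classes of smooth rational curves $C_1$ and $C_2$. Their intersection numbers show that they meet once transversely and are disjoint from $\iota C_1\cup\iota C_2$. Let $S\subset E$ be the image of $C_1$. It is an embedded sphere of square $-2$. The image of $C_2$ provides a null-homotopy of its meridian, so $\pi_1(E\setminus S)\cong\pi_1(E)$.

Let $\rho$ be the Dehn twist along $S$, supported in a tubular neighbourhood. It lifts to the product of the twists along $C_1$ and $\iota C_1$. This lift acts on $\Lambda$ by the involution $r$ that exchanges $u$ and $v$ in both copies of $M$. In the notation of (2.1),
$$r\alpha_{nu}=\alpha_{nv}. \tag{5.1}$$

### Tools

A *dual* of an embedded sphere is an immersed sphere that meets it transversely in exactly one point. An embedded sphere has a dual if and only if removing it does not change $\pi_1$. Write $\lambda$ and $\mu$ for Wall's intersection and self-intersection numbers. We use the following results for oriented 4-manifolds with fundamental group $\mathbb Z/2$, which is a good group.

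* **(T1) Disc embedding** [FQ, §5.1; DET]. Let $W_i$ be framed, properly immersed discs with disjointly embedded boundaries. Suppose there are framed immersed spheres $g_i$ with $\lambda(W_i,g_j)=\delta_{ij}$ and $\lambda(g_i,g_j)=0=\mu(g_i)$. Then the framed boundaries of the $W_i$ bound disjoint, locally flat, framed embedded discs.
* **(T2) Sphere embedding** [DET, Ch. 20]. Let $x,y$ be framed immersed spheres with $\mu(x)=0$ and $\lambda(x,y)=1$. Then $x$ is homotopic to a locally flat framed embedded sphere that has a dual.
* **(T3) Quinn's theorems** [FQ, §§8.2, 9.3, 9.5]. Locally flat surfaces can be made transverse. They have normal bundles, which are unique up to ambient isotopy. A connected 4-manifold with an interior point removed is smoothable, relative to its boundary. These statements hold for any fundamental group.
* **(T4) Light bulb theorem** (Schneiderman–Teichner [ST, Theorem 1.1], extending Gabai [Ga]). In a smooth 4-manifold, fix a framed embedded sphere $G$. The smoothly embedded spheres in a given homotopy class that have $G$ as a dual fall into at most $2^t$ smooth isotopy classes, where $t$ is the number of elements of order two in $\pi_1$. For us $t=1$.

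The idea of combining (T3) with (T4) also appears in work of Cha and Kim [CK].

Let $\mathcal S$ be the set of topological ambient isotopy classes of oriented locally flat spheres in $E$ that have a dual and have a lift to $K$ in the class $\delta_1$. It contains the class of $S$.

**Lemma 5.1.** *The set $\mathcal S$ has at most two elements.*

*Proof.* Identify $\pi_2(E)=H_2(K)$ with $\Lambda$. Then
$$\lambda(x,y)=x\cdot y+(x\cdot\theta y)\,\iota\ \in\ \mathbb Z[\pi_1E].$$
Since $K$ is spin, every immersed sphere in $E$ can be made framed by adding local kinks. It then satisfies $\lambda(x,x)=2\mu(x)$ in $\mathbb Z[\pi_1E]$.

We first note the following fact.

> $(*)$ If an embedded sphere $P$ has a dual, then every class $x$ with $\lambda(x,P)=1$ is represented by a framed dual of $P$.

To see this, take a dual $x_0$ with $\lambda(x_0,P)=1$. The class $x-x_0$ is orthogonal to both lifts of $P$, so it comes from the homology of their complement in $K$. That complement is simply connected, so $x-x_0$ is represented by a sphere in $E\setminus P$. Tube this sphere to $x_0$ and add kinks.

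We have $\lambda(v,v)=0$ and $\lambda(v,u)=1$. By (T2), the class $v$ is represented by a locally flat framed embedded sphere $G$ that has a dual.

*Claim: every sphere $P$ representing an element of $\mathcal S$ can be isotoped to meet $G$ transversely in one point.*

We follow the middle-level argument in the proof of the s-cobordism theorem [DET, Ch. 20]. Make $P$ transverse to $G$, and note that $\lambda(P,G)=1$. By $(*)$, choose a framed dual $P^\perp$ of $P$ in the class $v$, and a framed dual $G^\perp$ of $G$ in the class $u+v$. Then
$$\lambda(P^\perp,G)=0,\qquad\lambda(G^\perp,P)=0.$$

Pair the points of $P^\perp\cap G$ by immersed Whitney discs, and frame these by boundary twisting. Remove their interior intersections with $G$ by tubing into parallel copies of $G^\perp$. Remove their intersections with $P$ by pushing $P$ off across the boundary arcs that lie on $G$. These finger moves of $P$ through $G$ are isotopies of $P$. Whitney moves on $P^\perp$ now make it disjoint from $G$, and it is still a framed dual of $P$.

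Repeat this with the roles of $P$ and $G$ exchanged. Afterwards each of $P^\perp$ and $G^\perp$ meets $P\cup G$ in exactly one point. So the exterior $X$ of $P\cup G$ has fundamental group $\mathbb Z/2$.

Pair all but one of the points of $P\cap G$ by framed immersed Whitney discs $W_i$. By tubing into $P^\perp$ and $G^\perp$, arrange that their interiors miss $P\cup G$. Take a small Clifford torus at one corner of each $W_i$. These tori are disjoint, and the $i$-th meets $W_i$ once and misses the other discs.

Cap each torus in $X$, using meridional discs tubed into $P^\perp$ and $G^\perp$, and contract it to a sphere $g_i$. Each cap is used twice with opposite signs, and the tori are $\pi_1$-trivial in $X$. So all intersections involving caps cancel algebraically, and the $g_i$ satisfy the hypotheses of (T1). We obtain disjoint embedded framed Whitney discs, and the Whitney moves along them prove the claim.

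Now let $P_1,P_2,P_3$ represent elements of $\mathcal S$. By the claim and (T3), we may assume that they meet $G$ once each, at distinct points, and that all four spheres are in general position. Their union has a neighbourhood that is a plumbing of disc bundles. This plumbing has a smooth structure in which all four spheres are smooth. By (T3), the structure extends to $E$ minus a point. It need not be the original smooth structure.

Removing a point changes neither $\pi_1$ nor $\pi_2$. So in this smooth manifold the $P_i$ are homotopic and have the common framed embedded dual $G$. By (T4), two of them are smoothly isotopic. The ambient isotopy can be taken to have compact support, so it extends to a topological isotopy of $E$. ∎

The group $I(E)$ acts on $\mathcal S$. Let $J$ be the stabiliser of the class of $S$. By Lemma 5.1, it has index at most two.

**Lemma 5.2.** *If $f\in J$, then $f\rho f^{-1}\rho^{-1}\in\operatorname{Ex}(E)$.*

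*Proof.* The map $f$ is topologically isotopic to a homeomorphism that preserves $S$ and its orientation. By uniqueness of normal bundles, we may assume that this homeomorphism is a vector bundle automorphism near $S$.

The groups $\operatorname{Homeo}^+(S^2)$ and $\operatorname{Map}(S^2,GL_2^+(\mathbb R))$ are path connected. So, by isotopy extension, we may assume that the homeomorphism is the identity near $S$. It then commutes with a representative of $\rho$ that has sufficiently small support. ∎

**Proof of Theorem (c).** Put $f_n=f_{\alpha_{nu}}$ for $n\ge1$. Infinitely many of the $f_n$ lie in one coset of $J$. So there are infinitely many pairwise disjoint pairs $\{m,n\}$ of distinct positive integers with $f_m^{-1}f_n\in J$. For each such pair, Lemma 5.2 gives
$$c_{m,n}=(f_m^{-1}f_n)\,\rho\,(f_m^{-1}f_n)^{-1}\rho^{-1}\in\operatorname{Ex}(E).$$
By part (a), (4.1) and (5.1),
$$w(c_{m,n})=e_{\alpha_{mu}}+e_{\alpha_{nu}}+e_{\alpha_{mv}}+e_{\alpha_{nv}}.$$
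These vectors are nonzero and have pairwise disjoint supports. Hence $w(\operatorname{Ex}(E))$ is an $\mathbb F_2$-vector space of countably infinite dimension. This completes the proof of the Theorem. ∎
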